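\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title{Do Carmo's Question for Complete Embedded Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a complete embedded hypersurface of Euclidean space with nonzero constant mean curvature and finite Morse index is a round sphere. The dimension is arbitrary, the embedding need not be proper, and neither curvature nor area is assumed to be bounded on compact subsets of space. This answers do Carmo's question for embedded hypersurfaces. The same proof shows that complete embedded two-sided minimal hypersurfaces of finite index in closed manifolds of positive Ricci curvature are compact, in every dimension.

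The gap between the hypersurface and its next sheet has polynomially growing integral, and is almost a Jacobi field where it is thin. We truncate it by a small multiple of a global supersolution, and use a Rellich inequality to show that the thick part contributes an error of higher order. The required curvature estimates come from the heat flow and use no area bound.
\end{abstract}

\section{Introduction}

Do Carmo \cite{dC} asked whether a complete noncompact stable hypersurface of constant mean curvature (CMC) in $\R^{n+1}$ has to be minimal. Niu \cite{Niu} recently gave a positive answer in every dimension for properly embedded hypersurfaces of finite index. Properness is essential to his argument: it makes the hypersurface bound a domain, makes ambient cutoffs compactly supported, and makes inscribed balls touch at smooth points.

We remove this assumption. Throughout, an embedding is an immersion that is a homeomorphism onto its image. The image need not be closed.

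\begin{theorem}\label{thm:main}
Let $n\ge2$, and let $\Sigma^n\subset\R^{n+1}$ be a connected, complete, embedded hypersurface without boundary, with constant mean curvature $H\ne0$. If $\Sigma$ has finite Morse index, then it is a round sphere.
\end{theorem}

A priori, such a hypersurface could be bounded, have infinite area in a ball, and accumulate on a set along which its curvature blows up. The proof works in other ambient manifolds, and it needs less than embeddedness: one free normal segment is enough.

\begin{theorem}\label{thm:general}
Let $n\ge2$, and let $M^{n+1}$ be a Riemannian covering of a closed manifold, with polynomial volume growth. Let $\Sigma^n\to M$ be a connected, complete, two-sided, injectively immersed hypersurface without boundary, with constant mean curvature $H$ and finite Morse index. Assume that
\begin{equation}\label{eq:positive}
 nH^2+\inf\Ric_M>0.
\end{equation}
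Assume also that some nontrivial geodesic segment leaves $\Sigma$ orthogonally and meets $\Sigma$ only at its initial point; this holds if $\Sigma$ is embedded. Then $\Sigma$ is compact.
\end{theorem}

In particular, a closed manifold of positive Ricci curvature contains no complete embedded two-sided stable minimal hypersurface. A hypersurface that is stable under volume-preserving variations has index at most one. Hence, by \cite{BCE}, the complete embedded two-sided CMC hypersurfaces of $\mathbb S^{n+1}$ with this property are the geodesic spheres. The growth assumption on $M$ cannot be dropped, since hyperbolic spaces of high dimension contain stable tubes with $H>1$ \cite{Wang}.

Applying the proof to limit leaves gives a consequence with no stability hypothesis.

\begin{theorem}\label{thm:proper}
Let $n\ge2$. A complete injectively immersed hypersurface in $\R^{n+1}$ with nonzero constant mean curvature is properly embedded if its second fundamental form is bounded on the preimage of each compact set.
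\end{theorem}

For immersed hypersurfaces, do Carmo's question has been answered for $n\le6$; see Frensel \cite{Fre}, Cheng \cite{Che}, Elbert--Nelli--Rosenberg \cite{ENR}, Chen--Hong--Li \cite{CHL}, Miranda \cite{Mir} and Wang \cite{Wang}. Theorem~\ref{thm:main} is therefore new for $n\ge7$. The earlier results in all dimensions assume a volume growth bound \cite{AdC,INS} or proper embeddedness \cite{INS,Niu}. In positive curvature, compactness was known for minimal immersions with $n\le5$ when the sectional curvature is also nonnegative \cite{CMR}, and for CMC immersions into round spheres with $n\le6$ \cite{Wang}. Meeks--Tinaglia \cite{MT} reduced the statement of Theorem~\ref{thm:proper} to the nonexistence of complete stable examples, which gives it in low dimensions; see also \cite{TZ}.

We do not treat general immersions in dimensions $n\ge7$. Among injective immersions in $\R^{n+1}$, one case remains open: a hypersurface that accumulates on itself from both sides at every point and also has unbounded curvature in some bounded region.

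\subsection*{Notation and preliminaries}

We use the following notation.
\begin{list}{}{\setlength{\labelwidth}{2.6cm}\setlength{\leftmargin}{2.9cm}%
\setlength{\labelsep}{0.3cm}\setlength{\itemsep}{0.15em}%
\renewcommand{\makelabel}[1]{#1\hfil}}
\item[$N,A,H$] the unit normal, the shape operator $A=-DN$, and $H=\frac1n\operatorname{tr}A\ge0$;
\item[$W,L$] the potential $W=|A|^2+\Ric_M(N,N)$ and the operator $L=\Delta+W$;
\item[$B_s(x),\B_s(x)$] geodesic balls in $\Sigma$ and in $M$, respectively;
\item[$P_t,p_t$] the heat semigroup and the minimal heat kernel of $\Sigma$;
\item[$\|\cdot\|$] the norm of $L^2(\Sigma)$;
\item[$\D$] the domain of $\Delta$ in $L^2(\Sigma)$, with $\|f\|_\D=\|f\|+\|\Delta f\|$.
\end{list}
Since $\Sigma$ is complete, $C_c^\infty(\Sigma)$ is dense in $\D$. For the standard facts on the heat semigroup used below, see \cite{Gri}.

The Morse index is the index of the form $\int|\nabla\varphi|^2-W\varphi^2$ on $C_c^\infty(\Sigma)$. If it is finite, the form is nonnegative on functions supported outside some compact set. A partition of unity then gives
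\begin{equation}\label{eq:S}
 \int_\Sigma|A|^2\varphi^2\le\int_\Sigma|\nabla\varphi|^2+\delta^2\int_\Sigma\varphi^2,
 \qquad\varphi\in H^1(\Sigma),
\end{equation}
for some $\delta>0$.

Fix an isometric immersion $X:M\to\R^K$ whose second fundamental form $\II$ has bounded derivatives of all orders. For $M=\R^{n+1}$ take the identity; in general, compose the covering map with a Nash embedding. We regard $X$ and $N$ as $\R^K$-valued functions on $\Sigma$. Call $\Sigma$ \emph{$\delta$-controlled} if \eqref{eq:S} holds and
\[
 H\le\delta,\qquad \operatorname{inj}(M)\ge\delta^{-1},\qquad
 |\nabla^k\II|\le\delta^{k+1}\quad(0\le k\le10).
\]
A hypersurface of finite index is $\delta$-controlled for some $\delta$. Multiplying lengths by $\lambda$ replaces $\delta$ with $\delta/\lambda$.

The \emph{regularity scale} is the positive $1$-Lipschitz function
\[
 r(x)=\sup\{0<s\le\delta^{-1}:\ |A|\le s^{-1}\text{ on }B_s(x)\}.
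\]
Interior estimates give $|\nabla^kA|\le Cr^{-k-1}$ for $k\le3$. Fix a small $\theta=\theta(n,K)$ so that $B_{10\theta r(x)}(x)$ is a graph of small gradient in normal coordinates. We call $B_{\theta r(x)}(x)$ the \emph{cell} at $x$. Every subset of $\Sigma$ can be covered, with bounded overlap, by cells centered in it. If $\delta_j\to0$ and $r(x_j)=1$, then after rigid motions the cells at $x_j$ subconverge in $C^4$ to a minimal disc in $\R^{n+1}\subset\R^K$.

\subsection*{Outline of the proof}

Suppose that $\Sigma$ is noncompact. Let $d(x)$ be the normal distance from $x$ to the next sheet with the same orientation, truncated at $\eps r(x)$. As in \cite{Niu}, the normal map shows that $\int_{B_R}d$ grows polynomially (Proposition~\ref{prop:volume}). Where $d$ is not truncated, it is almost a supersolution of $L$. A positive supersolution with this growth cannot exist when $W\ge c>0$. But the truncation produces an error of size $r^{-1}$, and this is as large as the main term $Wd$.

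We therefore construct a positive function $u$ with
\[
 \Delta u\le-\lambda Wu,\qquad \int_\Sigma u^2r^{-4}<\infty,
\]
and consider $f=\min\{au,d\}$ for small $a>0$. The error now occurs only where $au$ is at least comparable to $\eps r$, so its integral is $O(a^2)$. The main term is at least a multiple of $a$, which is a contradiction.

Two facts are needed to carry this out.
\begin{itemize}
\item Every small cell carries a definite amount of curvature (Proposition~\ref{prop:curved}). This allows us to replace $|A|$ by $r^{-1}$ in integral estimates.
\item Sheets that pass close to each other have comparable regularity scales (Lemma~\ref{lem:onesided}). This is a one-sided curvature estimate, in the spirit of \cite{CM}.
\end{itemize}
The sheeting theorems of Schoen--Simon \cite{SS} and Bellettini \cite{Bel} require area bounds, which we do not have. Sections~\ref{sec:stability} and~\ref{sec:curved} provide a substitute.

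\section{Consequences of the stability inequality}\label{sec:stability}

In this section and the next, $\Sigma$ is any connected, complete, two-sided immersed CMC hypersurface that is $\delta$-controlled. We assume $\delta\le1$, and constants depend only on $n$ and $K$ unless indicated.

The first lemma collects known inequalities. The estimate for one-forms underlies the vanishing and one-end theorems of \cite{Pal,CSZ}, and the bound for $|A|^4$ is the argument of Schoen--Simon--Yau \cite{SSY}.

\begin{lemma}\label{lem:basic}
Let $q=2n/(n-1)$. For $\varphi\in H^1$, for compactly supported $H^1$ one-forms $\omega$, and for $f\in\D$,
\begin{align}
 \|\varphi\|_{L^q}+\||A|\varphi\|&\le C\|\varphi\|_{H^1},\label{eq:sob}\\
 \int|\nabla\omega|^2+|A|^2|\omega|^2&\le C\int|d\omega|^2+|d^*\omega|^2+|\omega|^2,\label{eq:forms}\\
 \int|\nabla^2f|^2+|A|^2|\nabla f|^2+|A|^4f^2&\le C\|f\|_\D^2.\label{eq:rellich}
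\end{align}
\end{lemma}

\begin{proof}
The mean curvature of $\Sigma$ in $\R^K$ is bounded. Thus \eqref{eq:sob} follows from \eqref{eq:S} and the Michael--Simon inequality \cite{MS}, applied to $\varphi^2$.

Each principal curvature satisfies
\begin{equation}\label{eq:kappa}
 \kappa_i^2\le\tfrac{n-1}{n}|A|^2+2H|A|+H^2.
\end{equation}
The Gauss equation therefore gives $\Ric_\Sigma\ge-(1-\frac1{2n})|A|^2-C$, and the Bochner formula yields
\[
 \int|\nabla\omega|^2\le\int|d\omega|^2+|d^*\omega|^2+(1-\tfrac1{2n})|A|^2|\omega|^2+C|\omega|^2.
\]
Applying \eqref{eq:S} to $|\omega|$ proves \eqref{eq:forms}.

It suffices to prove \eqref{eq:rellich} for $f\in C_c^\infty$. Taking $\omega=df$ bounds the first two terms. Put $w=(1+|A|^2)^{1/2}$. The Simons identity and the refined Kato inequality $|\nabla A|^2\ge(1+\frac1n)|\nabla|A||^2-C$ give
\[
 w\Delta w+|A|^2w^2\ge\tfrac1n|\nabla w|^2-Cw^3.
\]
Inserting $wf$ in \eqref{eq:S} and integrating by parts, we get
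\[
 \int|\nabla w|^2f^2\le C\int w^2|\nabla f|^2+w^3f^2.
\]
A second use of \eqref{eq:S} bounds $\int w^4f^2$ by the same quantity. Young's inequality absorbs the term $w^3f^2$.
\end{proof}

The next lemma says that an intrinsic ball cannot be cut into two large pieces at small cost.

\begin{lemma}\label{lem:cut}
There is $\eps_0>0$ with the following property. If $F\in H^1(B_4(x))$, $0\le F\le1$, and
\[
 E:=\int_{B_4(x)}|\nabla F|^2+F^2(1-F)^2\le\eps_0,
\]
then
\[
 \min\Bigl\{\int_{B_3(x)}F^2,\ \int_{B_3(x)}(1-F)^2\Bigr\}\le CE.
\]
\end{lemma}

\begin{proof}
Let $U_k=B_{3+2^{-k}}(x)$. We construct functions $F_k:U_k\to[0,1]$, starting from $F_0=F$, and write $E_k$ for the corresponding energy on $U_k$.

Suppose that $E_k\le1$. Let $v$ minimize $\int_{U_k}|\nabla v|^2+(v-F_k)^2$ in $H^1(U_k)$. The minimum is at most $E_k$, and $\Delta v=v-F_k$. Choose a cutoff $\chi$ supported in $U_k$, equal to one on $U_{k+1}$, with $|\nabla\chi|\le C2^k$. By \eqref{eq:forms} for $\omega=\chi\,dv$ and \eqref{eq:sob},
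\begin{equation}\label{eq:gain}
 \|\chi\nabla v\|_{L^q}^2\le C4^kE_k.
\end{equation}

Where $\frac14\le v\le\frac34$, either $|v-F_k|\ge\frac18$ or $\frac18\le F_k\le\frac78$. This set therefore has volume at most $CE_k$. Let $T=U_{k+1}\cap\{\frac13\le v\le\frac23\}$. Apply \eqref{eq:sob} to $\chi\beta(v)$, where $\beta$ equals one on $[\frac13,\frac23]$ and is supported in $[\frac14,\frac34]$. We obtain
\begin{equation}\label{eq:T}
 \Vol(T)\le(C4^kE_k)^{n/(n-1)}.
\end{equation}

Let $\Theta$ be the continuous function that is zero below $\frac13$, one above $\frac23$, and linear in between. Set $F_{k+1}=\Theta(v)$. H\"older's inequality, \eqref{eq:gain} and \eqref{eq:T} give
\[
 E_{k+1}\le9\Vol(T)^{1/n}\|\chi\nabla v\|_{L^q}^2+\Vol(T)\le C^{k+1}E_k^{1+1/n}.
\]
Hence $E_k\le2^{-k}E$ if $\eps_0$ is small. Moreover,
\[
 |F_{k+1}-F_k|\le3|v-F_k|+CF_k(1-F_k),
\]
so $F_k$ converges in $L^2(B_3(x))$ to a function within distance $CE^{1/2}$ of $F$. The limit has zero gradient and takes values in $\{0,1\}$. It is constant because the ball is connected.
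\end{proof}

For a unit vector $e\in\R^K$, set $\nu=\langle N,e\rangle$, and call $g=(1-\nu^2)^{1/2}$ the \emph{tilt} relative to $e$. The component $e^\top$ tangent to $\Sigma$ satisfies $|e^\top|\le g$, and
\begin{equation}\label{eq:nu}
 \nabla\nu=-Ae^\top+O(\delta),\qquad
 \Delta\nu=-|A|^2\nu+O(\delta|A|+\delta^2).
\end{equation}
The following is Bellettini's iteration \cite{Bel}, carried out on intrinsic balls.

\begin{lemma}\label{lem:tilt}
Consider a sequence with $\delta_j\to0$ and $\int_{B_3(x_j)}g_j^2\to0$. Then $\sup_{B_2(x_j)}|A|\to0$.
\end{lemma}

\begin{proof}
We omit the index $j$ and fix $0<k\le1/(8n)$. On $\{g>0\}$ we have $g\Delta g=-\nu\Delta\nu-g^{-2}|\nabla\nu|^2$. By \eqref{eq:kappa} and \eqref{eq:nu}, on $\{g\ge k\}$,
\[
 g\Delta g+|A|^2g^2\ge\tfrac1{2n}|A|^2-C_k,\qquad |\nabla g|\le|A|+C_k.
\]
For $k\le l\le2k$ it follows that $\Delta g+|A|^2(g-l)\ge\frac1{4n}|A|^2-C_k$ on $\{g>l\}$. Inserting $\chi(g-l)_+$ in \eqref{eq:S} gives
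\begin{equation}\label{eq:cacc}
 \int\chi^2(g-l)_+|A|^2\le C_k\int_{\{g>l\}}\chi^2+|\nabla\chi|^2.
\end{equation}

Let $l_i=(2-2^{-i})k$, $s_i=\frac52+2^{-i-1}$, and $m_i=\Vol(B_{s_i}\cap\{g>l_i\})$. Write $l'$ and $s'$ for the midpoints between the values at $i$ and $i+1$. By \eqref{eq:cacc},
\[
 \int_{B_{s'}\cap\{g>l'\}}|\nabla g|^2\le C_k8^im_i.
\]
Applying \eqref{eq:sob} to a cutoff times $(g-l')_+$, we find $m_{i+1}\le C_k^{i+1}m_i^{n/(n-1)}$. Since $m_0\le k^{-2}\int_{B_3}g^2$, for large $j$ we get $m_i\to0$, that is, $g\le2k$ on $B_{5/2}$.

Thus $g\to0$ uniformly on $B_{5/2}$. Near each point of $B_2$, the hypersurface is then a graph over a disc of fixed size, with gradient tending to zero. Interior elliptic estimates finish the proof.
\end{proof}

\section{Curvature at the regularity scale}\label{sec:curved}

We first show that the heat flow starting from a cell must reach tilted parts of $\Sigma$.

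\begin{proposition}\label{prop:heat}
There are $\delta_0,\eta>0$ with the following property. Suppose that $\delta\le\delta_0$ and $r(x)=1$. Let $B$ be the cell at $x$ and $g$ the tilt relative to $e=N(x)$. Then
\[
 \int_0^1\|g\,P_t1_B\|^2\,dt\ge\eta.
\]
\end{proposition}

\begin{proof}
Suppose that the integral tends to zero along a sequence with $\delta\to0$. We omit the index and translate so that $X(x)=0$. Comparison with the Dirichlet heat kernel of $B_{2\theta}(x)$ gives
\begin{equation}\label{eq:lower}
 p_t(y,z)\ge c\qquad(y,z\in B,\ \tfrac12\le t\le1).
\end{equation}
Hence $\int_Bg^2\to0$, and $B$ converges to a flat disc orthogonal to $e$.

\medskip
\noindent\emph{Step 1: An approximate Gaussian.}
Put $X'=X-\langle X,e\rangle e$. Fix a smooth $\chi_0:[0,\infty)\to[0,1]$ equal to one on $[0,\theta/4]$ and zero beyond $\theta/2$. For a small fixed $\tau>0$, define
\[
 f_0=1_B\,\chi_0(|X|)\,(4\pi\tau)^{-n/2}e^{-|X'|^2/4\tau},\qquad f_t=P_tf_0.
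\]
Then $f_0\in C_c^\infty(B)$, $\|f_t\|_\D\le C_\tau$, and $0\le f_t\le C_\tau P_t1_B$. By \eqref{eq:nu}, $|\nabla g^2|\le2g|A|+C\delta$. Integrating by parts and using \eqref{eq:rellich}, we obtain
\begin{equation}\label{eq:gradtilt}
 \|g\nabla f_t\|^2=-\int g^2f_t\Delta f_t-\int f_t\langle\nabla g^2,\nabla f_t\rangle
 \le C_\tau(\|gf_t\|+\delta).
\end{equation}
In particular, $\int_0^1\|g\nabla f_t\|^2dt\to0$.

\medskip
\noindent\emph{Step 2: Translations almost commute with the heat flow.}
For a unit vector $b\perp e$, let $X_b=\langle X,b\rangle$ and $\partial_bf=\langle\nabla X_b,\nabla f\rangle$. Since $|\langle N,b\rangle|\le g$,
\[
 |\nabla^2X_b|\le g|A|+C\delta,\qquad|\Delta X_b|\le C\delta.
\]
Integration by parts gives
\begin{equation}\label{eq:stress}
 \int\partial_bf\,\Delta\psi+\partial_b\psi\,\Delta f
 =\int\Delta X_b\,\langle\nabla f,\nabla\psi\rangle-2\nabla^2X_b(\nabla f,\nabla\psi)
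\end{equation}
for $f,\psi\in C_c^\infty$. By \eqref{eq:rellich}, this extends to $f,\psi\in\D$. Define
\[
 Y_b(t)=2(t+\tau)\,\partial_bf_t+X_bf_t,
\]
a quantity that vanishes for the Euclidean heat kernel. Recall Gaffney's estimate $\|e^{\varrho}P_t\varphi\|\le e^t\|e^{\varrho}\varphi\|$, where $\varrho=\dist_\Sigma(x,\cdot)$. Applied to $f_0$, $\Delta f_0$ and $\Delta^2f_0$, it shows that $X_bf_t$ lies in $\D$ and is differentiable in $L^2$.

Fix $t\le1$ and $\psi\in H^1$, and let $\psi_s=P_{t-s}\psi$. The spectral theorem gives $\int_0^t\|\psi_s\|_\D^2\,ds\le C\|\psi\|_{H^1}^2$. We compute
\begin{align*}
 \frac d{ds}\int\psi_s\,\partial_bf_s
 &=-\int\bigl(\partial_bf_s\,\Delta\psi_s+\partial_b\psi_s\,\Delta f_s\bigr)-\int\psi_s\,\Delta X_b\,\Delta f_s,\\
 \frac d{ds}\int\psi_sX_bf_s&=-\int\psi_s\bigl(2\partial_bf_s+f_s\Delta X_b\bigr).
\end{align*}
In the derivative of $\int Y_b(s)\psi_s$, the terms $\pm2\int\psi_s\partial_bf_s$ cancel. By \eqref{eq:stress} and \eqref{eq:rellich},
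\[
 \Bigl|\frac d{ds}\int Y_b(s)\psi_s\Bigr|\le C_\tau\bigl(\|g\nabla f_s\|+\delta\bigr)\|\psi_s\|_\D.
\]
Step 1 now gives
\[
 \int Y_b(t)\psi\le\|Y_b(0)\|\,\|\psi\|+o(1)\|\psi\|_{H^1}.
\]
Take $\psi=\chi^2Y_b(t)$, where $\chi$ is a cutoff equal to one on $B_4(x)$ and supported in $B_5(x)$. Its $H^1$ norm is at most $C_\tau$, by \eqref{eq:rellich}. Therefore, uniformly in $t\le1$,
\begin{equation}\label{eq:Y}
 \|Y_b(t)\|_{L^2(B_4)}\le\|Y_b(0)\|+o(1)\le\epsilon(\tau)+o(1).
\end{equation}
Here $\epsilon(\tau)\to0$ as $\tau\to0$, because on the limiting flat disc only the derivative of $\chi_0$ contributes to $Y_b(0)$.

\medskip
\noindent\emph{Step 3: The heat flow fills the ball.}
Choose $t\in[\frac12,1]$ so that $\|gf_t\|\to0$; then also $\|g\nabla f_t\|\to0$, by \eqref{eq:gradtilt}. For small $\tau$, we eventually have $\frac12\le\int f_0\le2$. Nash's argument and \eqref{eq:sob} give $\|f_t\|\le C$, and \eqref{eq:lower} gives $f_t\ge c$ on $B$. Both constants are independent of $\tau$.

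Let $v=f_t\,e^{|X'|^2/4(t+\tau)}$. Summing over an orthonormal basis of $e^\perp$, we have
\[
 2(t+\tau)\nabla v=e^{|X'|^2/4(t+\tau)}\Bigl(\sum_bY_b(t)\nabla X_b+2(t+\tau)\langle\nabla f_t,e^\top\rangle e^\top\Bigr).
\]
Now let $\tau\to0$ sufficiently slowly along the sequence. By \eqref{eq:Y},
\[
 \int_{B_4}|\nabla v|^2+g^2v^2\to0,\qquad\int_{B_4}v^2\le C,\qquad v\ge c\ \text{ on }B.
\]

Choose integers $m\to\infty$ with $m^2\int_{B_4}|\nabla v|^2\to0$, and divide $[c/2,c]$ into $m$ equal intervals. The preimage in $B_4$ of one of their interiors has volume at most $C/m$. Let $F$ be the function of $v$ that rises linearly from zero to one across this interval. Its energy in Lemma~\ref{lem:cut} tends to zero, and $F=1$ on $B$. The lemma gives $\int_{B_3}(1-F)^2\to0$. Consequently,
\[
 \int_{B_3}g^2\le\frac4{c^2}\int_{B_3}g^2v^2+\Vol\bigl(B_3\cap\{v\le c/2\}\bigr)\to0.
\]
By Lemma~\ref{lem:tilt}, eventually $r(x)\ge2$. This is a contradiction.
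\end{proof}

This gives a weak Hardy inequality for the regularity scale.

\begin{lemma}\label{lem:hardy}
After decreasing $\delta_0$, the following holds. If $\delta\le\delta_0$ and $0<s\le1$, then
\[
 \int_{\{s/2<r\le s\}}\varphi^2\le Cs^2\|\varphi\|_{H^1}^2,\qquad\varphi\in H^1(\Sigma).
\]
\end{lemma}

\begin{proof}
Define
\[
 \omega(y)=s^{-4}\int_0^{s^2}\!\!\int_\Sigma|N(z)-N(y)|^2p_t(y,z)\,dz\,dt\le4s^{-2}.
\]
For $U\in H^1$, the inequality $P_t1\le1$ and the spectral theorem give
\[
 \iint|U(z)-U(y)|^2p_t(y,z)\le2\int U(U-P_tU)\le2t\|\nabla U\|^2.
\]
We apply this to $\varphi$ and to the components of $U=\varphi N$. Since
\[
 |\varphi(y)|\,|N(z)-N(y)|\le|U(z)-U(y)|+|\varphi(z)-\varphi(y)|,
\]
it follows from \eqref{eq:sob} that
\begin{equation}\label{eq:omega}
 \int(\omega+|A|^2)\varphi^2\le C\|\varphi\|_{H^1}^2.
\end{equation}

Let $B$ be the cell at a point $x$ with $s/2<r(x)\le s$. We have $(P_t1_B)^2\le P_t1_B$ and $g(z)\le|N(z)-N(x)|$. Thus Proposition~\ref{prop:heat}, rescaled, gives
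\[
 \eta\,r(x)^{n+2}\le2s^4\int_B\omega+2s^2\int_B|N-N(x)|^2.
\]
If $s^{2-n}\int_B|A|^2$ and $\delta_0$ are small, the derivative bounds for $A$ make the last term less than half the left side. In either case, $\int_B(\omega+|A|^2)\ge cs^{n-2}$. Since also $\omega+|A|^2\le Cs^{-2}$ on $B$, the Poincar\'e inequality on $B$ gives
\[
 s^{-2}\int_B\varphi^2\le C\int_B|\nabla\varphi|^2+(\omega+|A|^2)\varphi^2.
\]
Sum over a covering by cells and use \eqref{eq:omega}.
\end{proof}

We can now prove the main estimate of this section.

\begin{proposition}\label{prop:curved}
There are $\delta_1,c>0$ such that, whenever $\delta\,r(x)\le\delta_1$, the cell $B$ at $x$ satisfies
\[
 \int_B|A|^2\ge c\,r(x)^{n-2}.
\]
\end{proposition}

\begin{proof}
Otherwise, rescaling gives a sequence with $r(x)=1$, $\delta\to0$ and $\int_B|A|^2\to0$. Let $g$ be the tilt relative to $N(x)$, and fix an integer $m\ge2$. Let $U$ be the component of $\{r>2^{-2m}\}$ containing $x$, and let $d_U$ be the path distance from $x$ within $U$. Define
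\[
 \xi=\min\Bigl\{1,\ 2+\frac{\log_2r}{m},\ \Bigl(2-\frac{d_U}{m}\Bigr)_+\Bigr\}\quad\text{on }U,
\]
and $\xi=0$ elsewhere. This function is Lipschitz and equals one on $B$. Summing Lemma~\ref{lem:hardy} over the $m$ dyadic scales between $2^{-2m}$ and $2^{-m}$, we obtain
\[
 \int|\nabla\xi|^2\varphi^2\le\frac Cm\|\varphi\|_{H^1}^2.
\]
Let $f_t=P_t1_B$. Then
\[
 \frac d{dt}\int(1-\xi)^2f_t^2\le2\int|\nabla\xi|^2f_t^2\le\frac Cm\|f_t\|_{H^1}^2.
\]
Since $(1-\xi)f_0=0$ and $\int_0^1\|f_t\|_{H^1}^2dt\le C$, it follows that $\|(1-\xi)f_t\|^2\le C/m$ for $t\le1$.

Any point where $\xi>0$ is joined to $x$ by a chain of overlapping discs, whose number and geometry are bounded in terms of $m$. Along a subsequence, such a chain converges to a chain of minimal discs. The first is flat, so by analyticity all of them lie in the same hyperplane. Hence $g\to0$ uniformly on $\{\xi>0\}$, and
\[
 \limsup\int_0^1\|gf_t\|^2dt\le\frac Cm.
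\]
For large $m$ this contradicts Proposition~\ref{prop:heat}.
\end{proof}

\section{Geometry of the gap function}\label{sec:gap}

We now fix $\Sigma$ and rescale so that $\delta=1$; thus $r\le1$. Constants may depend on $M$ and $\Sigma$.

For the application to limit leaves we allow certain self-touching. Call $\Sigma$ \emph{noncrossing} if the following holds whenever distinct points $x,y$ have the same image: $H>0$, $N(y)=-N(x)$, and a neighborhood of $y$ lies on the closed side of the sheet through $x$ into which $-N(x)$ points. Injective immersions are noncrossing. From here on, $\Sigma$ is assumed to be noncrossing.

\begin{lemma}\label{lem:onesided}
There is $c_1>0$ such that $\dist_M(x,y)\le c_1r(x)$ implies $r(y)\ge c_1r(x)$, for all $x,y\in\Sigma$.
\end{lemma}

\begin{proof}
Put $\rho=\theta r(x)/2$. Let $D$ and $D'$ be the components containing $x$ and $y$ of the preimage of $\B_\rho(x)$ in $\Sigma$. If $D'=D$, then $r(y)\ge r(x)/2$, so assume that $D'\ne D$.

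Let $h$ be the signed distance to the sheet through $x$. On $\B_\rho(x)$ it is smooth, vanishes exactly on the image of $D$, and satisfies $|Dh|=1$ and $|D^2h|\le C/r(x)$. By the noncrossing property, $h$ does not change sign on $D'$. We choose the sign so that $h\ge0$ there.

We claim that there are $\kappa,c_2>0$ with the following property. If $z\in\Sigma$ lies in $\B_{\rho/2}(x)$ and $r(z)\le\kappa r(x)$, then the cell at $z$ contains a point $z'$ with
\begin{equation}\label{eq:descent}
 h(z')\le h(z)-c_2r(z).
\end{equation}
If not, take counterexamples with $\kappa,c_2\to0$ and rescale by $r(z)^{-1}$. The cells converge to a minimal disc, which is not flat by Proposition~\ref{prop:curved}. The functions $(h-h(z))/r(z)$ converge to a nonconstant linear function on $\R^{n+1}$, whose restriction to the disc has a minimum at the center. By the maximum principle the disc is flat. This proves the claim.

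Suppose that $r(y)<c_1r(x)$, and apply \eqref{eq:descent} repeatedly, starting from $z_0=y$. The points $z_i$ remain in $D'$, where $h\ge0$. Hence, at every stage,
\[
 \sum_{i<k}r(z_i)\le\frac{h(y)}{c_2}\le\frac{c_1}{c_2}r(x).
\]
This also bounds $\dist_\Sigma(y,z_k)$, and so $r(z_k)\le c_1(1+c_2^{-1})r(x)$. If $c_1$ is small, the claim applies again and the process never stops. By completeness, $z_k$ converges to a point of $\Sigma$ at which $r=0$. This is impossible.
\end{proof}

A partition of unity on cells gives a smooth function $\tilde r$ with
\[
 r/2\le\tilde r\le r,\qquad|\nabla^k\tilde r|\le Cr^{1-k}\quad(k\le3).
\]
Fix a sign $\sigma=\pm1$, and write $\Phi(x,t)=\exp^M_x(\sigma tN(x))$. Call $t>0$ a \emph{return time} of $x$ if $\Phi(x,t)$ is the image of a point $y\in\Sigma$ with $\langle\partial_t\Phi,\sigma N(y)\rangle>0$. For small $\eps>0$, the \emph{gap function} is
\[
 d(x)=\inf\bigl(\{\eps\tilde r(x)\}\cup\{\text{return times of }x\}\bigr).
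\]
The constants in the rest of this section do not depend on $\eps$.

\begin{lemma}\label{lem:gap}
If $\eps$ is small, then near each point $d$ is the infimum of $\eps\tilde r$ and a family of positive functions $\phi$ satisfying
\begin{equation}\label{eq:phi}
 \phi\le C\eps r,\qquad|\nabla^k\phi|\le C\phi\,r^{-k}\quad(k\le3),\qquad|L\phi|\le C\eps\,\phi\,r^{-2}.
\end{equation}
In particular, $|\nabla d|\le Cd/r$. If $d$ is positive at one point, it is positive everywhere.
\end{lemma}

\begin{proof}
Fix $x$, and let $\theta_1$ be a small constant. Suppose that $x'\in B_{\theta_1r(x)}(x)$ has a return time $t\le\eps\tilde r(x')$, realized by $y$. By Lemma~\ref{lem:onesided}, $y$ is the center of a disc of radius comparable to $r(x)$, with curvature at most $C/r(x)$.

The distance $h$ from this disc to the sheet through $x$ has Hessian at most $C/r(x)$ in its signed form, does not change sign, and is at most $\eps r(x')$ at $y$. Its tangential gradient at $y$ is therefore $O(\sqrt\eps)$. For small $\theta_1$ and $\eps$, the disc thus contains the graph $\Phi(\cdot,\phi)$ of a function $\phi\ge0$ over $B_{4\theta_1r(x)}(x)$, with small gradient.

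The two sheets have the same orientation and the same mean curvature. Subtracting their equations shows that $\phi$ solves a homogeneous linear elliptic equation, with coefficients controlled at scale $r(x)$. The Harnack inequality and the Schauder estimates give $\phi>0$ and the first two bounds in \eqref{eq:phi} on $B_{2\theta_1r(x)}(x)$. Since $L$ is the linearization of the mean curvature operator, $|L\phi|\le C\phi^2r^{-3}$, which gives the third.

Conversely, every value of such a function $\phi$ is a return time. This proves the description of $d$. Finally, $|\nabla\log\phi|$ and $|\nabla\log\tilde r|$ are at most $C/r$, so the zero set of $d$ is both open and closed.
\end{proof}

The next estimate corresponds to the weighted volume bound in \cite{Niu}.

\begin{proposition}\label{prop:volume}
If $\eps$ is small, then for all $x_0\in\Sigma$ and $R>0$,
\[
 \int_{B_R(x_0)}d\le C\Vol_M\bigl(\B_{R+1}(x_0)\bigr).
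\]
\end{proposition}

\begin{proof}
Restrict $\Phi$ to $\{(x,t):x\in B_R(x_0),\ 0<t<d(x)/4\}$. Its Jacobian is at least $\frac12$, and its image lies in $\B_{R+1}(x_0)$. By the area formula, it suffices to bound the number of preimages of a point $z$. We show that the velocities $\partial_t\Phi$ at distinct preimages form an angle greater than $\pi/6$.

Suppose that $(x_1,t_1)\ne(x_2,t_2)$ violate this, with $t_2\le t_1$. Let $h$ be the signed distance to the sheet through $x_1$, increasing in the direction $\sigma N(x_1)$. Since $h(z)=t_1$, we have $0\le h(x_2)\le2t_1$. If $h(x_2)=0$, then $t_1=t_2$ and the two normal geodesics coincide. The points $x_1,x_2$ then have the same image and the same normal, so $x_1=x_2$, which is excluded.

Thus $h(x_2)>0$. Let $x'$ be the foot point of $x_2$ on the sheet through $x_1$. The angle between $Dh$ and $\sigma N(x_2)$ is at most $\pi/6+C\eps$. Hence $h(x_2)$ is a return time of $x'$, and
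\[
 d(x')\le2t_1<d(x_1)/2.
\]
On the other hand, $\dist_\Sigma(x',x_1)\le C\eps r(x_1)$. For small $\eps$, this contradicts $|\nabla d|\le Cd/r$.
\end{proof}

\section{The differential inequality for the truncated gap}

Assume now that $\Sigma$ is noncompact, has finite index, and satisfies \eqref{eq:positive}. Then $c(1+|A|^2)\le W\le Cr^{-2}$, and every cell $B$ satisfies
\begin{equation}\label{eq:Wcell}
 \int_BW\ge c\,r^{n-2}.
\end{equation}
For $r\le\delta_1$ this is Proposition~\ref{prop:curved}, and for $r>\delta_1$ it follows from $W\ge c$.

\begin{lemma}\label{lem:u}
There are $\lambda\in(0,1)$ and a smooth function $u>0$ on $\Sigma$ such that
\[
 \Delta u\le-\lambda Wu,\qquad|\nabla u|\le Cu/r,\qquad\int_\Sigma u^2r^{-4}<\infty.
\]
\end{lemma}

\begin{proof}
Stability outside a compact set and $W\ge c$ show that the essential spectrum of $-\Delta$ lies in $[c,\infty)$. The Sobolev inequality \eqref{eq:sob} bounds the volumes of unit balls from below, so $\Sigma$ has infinite volume and zero is not an eigenvalue. Therefore $G=(-\Delta)^{-1}$ is a bounded, positivity-preserving operator from $L^2$ to $\D$.

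By \eqref{eq:rellich}, multiplication by $W$ is bounded from $\D$ to $L^2$. Choose a nonzero $F\in C_c^\infty(\Sigma)$ with $F\ge0$. For small $\lambda$, the series
\[
 u=\sum_{k\ge0}(\lambda GW)^kGF
\]
converges in $\D$. Its sum solves $-\Delta u=\lambda Wu+F$, so it is smooth and positive.

The gradient bound follows from the Harnack inequality and interior estimates at scale $r$ away from the support of $F$, and from compactness near that support. Thus $u$ is comparable to a constant on each cell $B$. By \eqref{eq:Wcell},
\[
 \int_Bu^2r^{-4}\le C\int_BW^2u^2.
\]
Summing over cells proves the last assertion, since $Wu\in L^2$.
\end{proof}

\begin{proposition}\label{prop:f}
Suppose that $d>0$. For $a>0$, set $f=\min\{au,d\}$ and $S_a=\{au\ge\eps\tilde r\}$. Then $|\nabla f|\le Cf/r$, and
\begin{equation}\label{eq:f}
 \Delta f+\lambda Wf\le C\eps\,f\,r^{-2}+Cr^{-1}1_{S_a}
\end{equation}
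in the sense of distributions. The constants are independent of $a$ and $\eps$.
\end{proposition}

\begin{proof}
The gradient bound follows from Lemmas~\ref{lem:gap} and~\ref{lem:u}. Locally, $f$ is the infimum of a family that is bounded in $C^3$, so it is semiconcave. It therefore has a second-order expansion almost everywhere, and the singular part of $\Delta f$ is nonpositive \cite[Chapter~6]{EG}. It suffices to check \eqref{eq:f} at a point where the expansion exists.

At such a point, $f$ is touched from above by $au$, by $\eps\tilde r$, or by a $C^2$ limit $\phi$ of functions from Lemma~\ref{lem:gap}. In the first case, the left side of \eqref{eq:f} is nonpositive. In the second, the point belongs to $S_a$ and the left side is at most $C\eps/r$. In the third, it is at most $L\phi\le C\eps fr^{-2}$, because $\lambda<1$ and $W>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
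We prove the theorem for all noncrossing immersions. Suppose that $\Sigma$ is noncompact. Let $x_0$ be the initial point of the free normal segment, and choose $\sigma$ to be its direction. Then $d(x_0)>0$, and so $d>0$ everywhere by Lemma~\ref{lem:gap}.

Fix $p\ge2$ so large that $R^{-p}\Vol_M(\B_{R+2}(x_0))\to0$. Let
\[
 \chi=\bigl(1-\dist_\Sigma(x_0,\cdot)/R\bigr)_+,\qquad I=\int_\Sigma f\chi^pr^{-2}.
\]
By completeness, $\chi$ has compact support. On a cell $B$, the function $f$ is comparable to a constant and $\chi$ oscillates by at most $r/R$. Thus \eqref{eq:Wcell} gives
\[
 \int_Bf\chi^pr^{-2}\le C\int_BWf\chi^p+CR^{-p}\int_Bf,
\]
where we used $r^{p-2}\le1$. Summing over cells, we get
\begin{equation}\label{eq:I1}
 I\le C\int_\Sigma Wf\chi^p+CR^{-p}\int_{B_{R+1}(x_0)}f.
\end{equation}

Testing \eqref{eq:f} with $\chi^p$ and using $|\nabla f|\le Cf/r$ gives
\begin{equation}\label{eq:I2}
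 \lambda\int_\Sigma Wf\chi^p\le C\eps I+\frac CR\int_\Sigma f\chi^{p-1}r^{-1}+C\int_{S_a}r^{-1}.
\end{equation}
By Young's inequality, $R^{-1}\chi^{p-1}r^{-1}\le\eps\chi^pr^{-2}+C_\eps R^{-p}$. The constants in \eqref{eq:I1} and \eqref{eq:I2} do not depend on $\eps$, so we can fix $\eps$ small enough to absorb the multiples of $I$. Since $f\le d$, we obtain
\[
 I\le CR^{-p}\int_{B_{R+1}(x_0)}d+C\int_{S_a}r^{-1}.
\]

The first term tends to zero as $R\to\infty$, by Proposition~\ref{prop:volume}. On $S_a$ we have $2au\ge\eps r$. Hence, by Lemma~\ref{lem:u},
\[
 \int_{S_a}r^{-1}\le\frac{4a^2}{\eps^2}\int_\Sigma u^2r^{-3}\le Ca^2.
\]
Letting $R\to\infty$ and dividing by $a$, we arrive at
\[
 \int_\Sigma\min\{u,d/a\}\,r^{-2}\le Ca.
\]
As $a\to0$, the left side increases to $\int_\Sigma ur^{-2}>0$. This contradiction shows that $\Sigma$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
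Since $H\ne0$, the hypersurface is two-sided and \eqref{eq:positive} holds. Since it is embedded, each of its points has an ambient neighborhood that meets $\Sigma$ in a single disc. Short normal segments are therefore free, and $\Sigma$ is compact by Theorem~\ref{thm:general}. By Alexandrov's theorem, it is a round sphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proper}]
Orient $\Sigma$ so that $H>0$, and suppose that it is not proper. Let $\Lambda\subset\R^{n+1}\times\mathbb S^n$ be the set of limits of $(X(x_j),N(x_j))$ over sequences $x_j$ that diverge in $\Sigma$. It is closed and nonempty.

By the local curvature bound, each element of $\Lambda$ lies on a limit disc of mean curvature $H$ and of locally uniform size. Limit discs cannot cross, because $\Sigma$ is injective. If two of them meet with the same normal, they agree there by the strong maximum principle. If they meet with opposite normals, comparison of mean curvatures shows that each lies on the side of the other opposite to its normal. The discs therefore fit together into complete noncrossing hypersurfaces, the limit leaves of $\Sigma$.

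Meeks--P\'erez--Ros \cite[Theorem~1]{MPR} proved that limit leaves of a codimension-one lamination by hypersurfaces of a fixed constant mean curvature are stable. Their result covers the present situation, including touching leaves \cite[Section~2]{MPR}. Our limit leaves are thus stable. They are also noncompact, since a constant function would otherwise violate stability.

Let $Z$ be the projection of $\Lambda$ to $\R^{n+1}$. If $Z\ne\R^{n+1}$, a shortest segment from a point outside $Z$ to $Z$ is a free normal segment for a limit leaf. This contradicts the noncrossing version of Theorem~\ref{thm:general}. Hence $Z=\R^{n+1}$.

No two limit discs can now touch with opposite normals. Indeed, a limit disc through a nearby point strictly between them would have to pass through their point of contact, and would then agree with one of them. So $\Lambda$ is the graph of a continuous unit vector field $\mathbf n$ on $\R^{n+1}$. The Harnack inequality for differences of nearby leaves shows that $\mathbf n$ is locally Lipschitz, and $\operatorname{div}\mathbf n=-nH$ almost everywhere. The divergence theorem gives
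\[
 nH\Vol(\B_R)\le\operatorname{Area}(\partial\B_R),
\]
which fails for large $R$.
\end{proof}

\end{document}
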